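# Tensor tomography with trapping in all dimensions, without a sign condition on the curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lefeuvre proved that the X-ray transform is s-injective on tensors of all orders on surfaces with strictly convex boundary, no conjugate points and hyperbolic trapped set. We extend this theorem to every dimension, under a condition that is automatic for those surfaces and holds in any dimension when there are no focal points. We also allow an arbitrary unitary connection and skew-Hermitian Higgs field, which is new already for surfaces. The main step shows that solutions of the transport equation are real-analytic in the velocity, although the metric is only smooth.

## 1. Introduction

Throughout, $(M,g)$ is a smooth compact connected Riemannian manifold of dimension $n\ge2$ with nonempty boundary, embedded in a closed connected manifold $\hat M$ of the same dimension. The geodesic flow is $\varphi_t$, its generator is $X$, and $Rw=R(w,v)v$ at $(x,v)\in SM$. The manifold is of *Anosov type* if it has strictly convex boundary, no conjugate points and a hyperbolic, possibly empty, trapped set.

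A function on $SM$ has *degree $\le m$* if its spherical harmonic components in $v$ of degree $>m$ vanish. Degree $\le-1$ means zero. An *attenuation* is a smooth map $A:SM\to\mathbb C^{r\times r}$ of degree $\le1$, that is, a connection plus a Higgs field. Along a geodesic of length $\ell$ joining boundary points, solve $\dot C_A+AC_A=0$ with $C_A(0)=\mathrm{Id}$, and put
$$I_Af(z)=\int_0^\ell C_A(t)^{-1}f(\varphi_tz)\,dt .$$
For $A=0$ and symmetric $m$-tensors this is the X-ray transform $I_m$. It is *s-injective* if it is injective on smooth divergence-free tensors.

### Known results

On surfaces of Anosov type, $I_m$ is s-injective for all $m$ by Lefeuvre [L]. The simple case is due to Paternain–Salo–Uhlmann [PSU13]. For $n\ge3$, the best results I know are the following.

* Guillarmou [G] treats manifolds of Anosov type for $m=0,1$, and for all $m$ if the curvature is nonpositive. Guillarmou–Mazzucchelli–Tzou [GMT] remove the convexity assumption in these cases.
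* On simple manifolds, $I_m$ is s-injective if the terminator value is at least $m(m+n-1)/(2m+n-2)$ [PSU15]. Requiring this for all $m$ forces nonpositive curvature.
* If there is a strictly convex function, which excludes trapping, the cases $m=2,4$ are in [SUV, dHUZ].
* Generic and real-analytic metrics are treated in [CL, BGJ].

For arbitrary skew-Hermitian attenuations there are results on simple surfaces [PSU12] and on manifolds with a strictly convex function [PSUZ]. With trapping, the known result requires strictly negative curvature [GPSU].

### New results

We use the following condition.

> **(U)** For every $(x,v)\in SM$ there is $\lambda\in\mathbb R$ such that no normal Jacobi field with $J(0)\ne0$ and $\dot J(0)=\lambda J(0)$ vanishes on the maximal geodesic through $(x,v)$.

In other words, some hypersurface germ normal to $v$ and umbilic at $x$ has no focal point along that geodesic. No regularity of $\lambda$ is required. Condition (U) excludes conjugate points, by (2.1) below. It holds in these cases.

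1. *Manifolds without focal points*, in any dimension. Take $\lambda=0$. This includes nonpositive curvature.
2. *Surfaces of Anosov type.* Such a surface lies in a slightly larger one without conjugate points ([G, §2], [L, §1.1]). So the Jacobi equation has a positive solution $y$ on each maximal geodesic. Take $\lambda=\dot y/y$.
3. More generally than case 2, whenever $\ddot y+\kappa y=0$ has a positive solution on each maximal geodesic, where $\kappa$ is the largest eigenvalue of $R$. This is Sturm comparison for $|J|''\ge-\kappa|J|$.

**Theorem 1.** *Let $(M,g)$, of any dimension $n\ge2$, have strictly convex boundary and hyperbolic trapped set, and satisfy (U). Let $A$ be a skew-Hermitian attenuation and $m\ge0$. If $f\in C^\infty(SM,\mathbb C^r)$ has degree $\le m$ and $I_Af=0$, then*
$$f=(X+A)p,\qquad p\text{ smooth of degree}\le m-1,\qquad p|_{\partial SM}=0 .$$
*In particular, $I_m$ is s-injective for every $m$.*

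The case $n=2$, $A=0$ is the main theorem of [L]. For $n\ge3$, Theorem 1 weakens the curvature hypotheses of [G] and [GPSU] to the absence of focal points, for all $m$ at once. For $n=2$ it removes the curvature hypothesis of [GPSU]. When $n\ge3$, (U) is stronger than the absence of conjugate points, and I do not settle the problem under that weaker hypothesis.

**Corollary 2.** *Let $(M,g)$ be as in Theorem 1.*

*(a) If two skew-Hermitian attenuations satisfy $C_{A_1}(\ell)=C_{A_2}(\ell)$ on all geodesics joining boundary points, then $A_2=G^{-1}XG+G^{-1}A_1G$ for a smooth $G:M\to U(r)$ with $G|_{\partial M}=\mathrm{Id}$.*

*(b) For some $N$, every smooth metric sufficiently $C^N$-close to $g$ with the same lens data is isometric to $g$ by a diffeomorphism fixing $\partial M$.*

### Structure of the proof

Let $\mathcal F=\{(x,v,w):(x,v)\in SM,\ 0\ne w\perp v\}$, and let $X$ act on $\mathcal F$ by parallel transport of $w$. A *weight* is a smooth function $\Phi>0$ on $\mathcal F$, positively homogeneous of degree one in $w$, such that
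$$\mathcal L\Phi:=X^2\Phi+\langle Rw,\nabla_w\Phi\rangle<0 .$$

**Proposition 3.** *Under the hypotheses of Theorem 1, a weight exists.*

**Theorem 4.** *Suppose $(M,g)$ has a weight. Let $A$ be an attenuation, skew-Hermitian if $n=2$. If $u\in C^\infty(SM,\mathbb C^r)$ vanishes on $\partial SM$ and $(X+A)u$ has degree $\le m$, then $u$ has degree $\le m-1$.*

We also use the following published result ([G, Proposition 5.5] for $A=0$, and [GPSU, Section 6] in general).

**Livšic theorem.** *Suppose $\partial M$ is strictly convex, the trapped set is hyperbolic and $A$ is skew-Hermitian. If $f$ is smooth and $I_Af=0$, then $f=(X+A)u$ for some $u\in C^\infty(SM,\mathbb C^r)$ vanishing on $\partial SM$.*

These three statements give the first assertion of Theorem 1. If $A=0$ and $f$ is an $m$-tensor, keep the part of $p$ with the parity of $m-1$. It is an $(m-1)$-tensor vanishing on $\partial M$, so $f$ is potential. Hence $f=0$ if it is divergence-free.

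For Corollary 2(a), use the skew-Hermitian attenuation $\hat AW=A_1W-WA_2$ on matrices, as in [PSU12]. Then $I_{\hat A}(A_1-A_2)=C_{A_1}(\ell)^{-1}C_{A_2}(\ell)-\mathrm{Id}=0$. Theorem 1 gives $p=p(x)$ such that $G=\mathrm{Id}-p$ solves $XG+A_1G-GA_2=0$. This $G$ is unitary, since it equals $C_{A_1}C_{A_2}^{-1}$ along geodesics issuing from $\partial M$. Part (b) holds on any manifold of Anosov type with $I_2$ s-injective, by [CGL, Theorem 1.8 and the paragraph after it].

Section 2 proves Proposition 3, and Sections 3–6 prove Theorem 4.

## 2. Construction of a weight

We trivialize the normal bundle of each geodesic by parallel transport.

### Step 1: the index form is uniformly positive

Let $\gamma:I\to M$ be a geodesic on a nontrivial closed interval, possibly unbounded, and let $t_0\in I$. By (U), the equation $\dot S+S^2+R=0$ has a symmetric solution on $I$ with $S(t_0)=\lambda(t_0)\mathrm{Id}$. It is bounded on $I$, by continuity near finite endpoints and by the standard Riccati comparison elsewhere. Normal Jacobi fields satisfy
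$$\tfrac{d}{dt}\langle\dot J-SJ,J\rangle=|\dot J-SJ|^2. \tag{2.1}$$

*A bounded normal Jacobi field vanishing at the finite endpoints of $I$ is zero.* Indeed, $\dot J$ is also bounded, so for $I=\mathbb R$ this follows from hyperbolicity. If $I$ is a half-line, then $J\to0$ at infinity, because limits of translates of $J$ are bounded Jacobi fields along trapped geodesics. For half-lines and compact intervals, integrating (2.1) now gives $\dot J=SJ$. Since $J$ has a zero, $J=0$.

It follows that, with $c>0$ independent of $\gamma$,
$$\mathrm{Ind}(Y):=\int_I\big(|\dot Y|^2-\langle RY,Y\rangle\big)dt\ \ge\ c\|Y\|_{H^1}^2,\qquad Y\in H^1_0(I). \tag{2.2}$$
As $R$ is bounded, it suffices to prove this with the $L^2$ norm on the right. We have $\mathrm{Ind}(Y)=\int|\dot Y-SY|^2\ge0$. So failure would give compact segments whose lowest Dirichlet eigenvalues tend to $0$. Their lengths are bounded below. Translate and normalize the eigenfunctions so that $\max|Y_j|=|Y_j(0)|=1$. A subsequence converges to a nonzero Jacobi field of the kind just excluded.

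### Step 2: a weak weight

For $z\in SM$, let $\ell_-\le0\le\ell_+$ be the exit times. By strict convexity they are continuous with values in $[-\infty,\infty]$, and $d(z)=\min(1,|\ell_-|,\ell_+)$ vanishes exactly on $\partial SM$.

For interior $z$, solve $-\ddot Y-RY=w\delta_0$ in $H^1_0(\ell_-,\ell_+)$ and set $G(z)w=Y(0)$. Put $G=0$ on $\partial SM$. By (2.2),
$$\Phi_0(z,w)^2:=\langle G(z)w,w\rangle=\sup_Y\frac{\langle w,Y(0)\rangle^2}{\mathrm{Ind}(Y)}\asymp d(z)|w|^2. \tag{2.3}$$
The map $G$ is continuous. At the boundary this follows from (2.3). In the interior, if $z_j\to z$, the solutions $Y_j$ are bounded in $H^1$, and every weak limit is the unique solution at $z$.

Fix a maximal geodesic. Consider the Jacobi fields that vanish at $\ell_-$, or are $H^1$ near $-\infty$ if $\ell_-=-\infty$. By (2.2), evaluation at any $t\in(\ell_-,\ell_+)$ is an isomorphism on this space. So these fields satisfy $\dot J=S^+J$ for a smooth symmetric Riccati solution $S^+$. Define $S^-$ in the same way from $\ell_+$. The jump of $\dot Y$ gives $G=(S^+-S^-)^{-1}$, and integrating (2.1) gives
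$$S^-(t)\le\lambda(t)\le S^+(t).$$
The Riccati equations yield
$$\dot G=GS^-+S^+G,\qquad \ddot G+GR+RG=2S^+GS^-.$$
Since $\mathcal L(\Phi_0^2)=2\Phi_0\mathcal L\Phi_0+2\dot\Phi_0^2$, we obtain
$$-\Phi_0\mathcal L\Phi_0=\dot\Phi_0^2-\langle S^+GS^-w,w\rangle=\langle(S^+-\lambda)G(\lambda-S^-)w,w\rangle+(\dot\Phi_0-\lambda\Phi_0)^2. \tag{2.4}$$
With $P=S^+-\lambda$, the matrix in the last expression is $P-PGP$. It is nonnegative because $0\le P\le G^{-1}$. Hence $\mathcal L\Phi_0\le0$.

### Step 3: strict decay

The operator $\mathcal L$ generates a diffusion over $\hat M$. Let $t_s$ be Brownian motion on $\mathbb R$, started at $0$, with generator $\partial_t^2$. Set $z_s=\varphi_{t_s}z$ and solve $dw_s/ds=R(z_s)w_s$ in the parallel frame. Choose a smooth $\chi\ge0$ on $\hat M$ vanishing exactly on $M$, and define the semigroups
$$Q^k_T\Psi=\mathbb E\Big[e^{-k\int_0^T\chi(z_s)ds}\,\Psi(z_T,w_T)\Big],\qquad Q_T\Psi=\mathbb E\big[\Psi(z_T,w_T);\ z_s\in SM\text{ for }s\le T\big].$$
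For continuous $\Psi\ge0$ of degree one in $w$, the functions $Q_T^k\Psi$ are continuous and decrease to $Q_T\Psi$ as $k\to\infty$. So $Q_T\Psi$ is upper semicontinuous.

*Claim: $Q_1\Phi_0<\Phi_0$ at every interior point $(z,w)$.*

Let $\sigma$ be the exit time of $t_s$ from $(\ell_-,\ell_+)$. Itô's formula and Fatou's lemma give
$$Q_1\Phi_0+\mathbb E\int_0^{\min(1,\sigma)}|\mathcal L\Phi_0|(t_s,w_s)\,ds\le\Phi_0 .$$
Suppose the claim fails at $(z,w)$. Wiener measure has full support, and $w_s$ depends continuously on the path. So $\mathcal L\Phi_0(t_s,w_s)=0$ along every continuous path in $(\ell_-,\ell_+)$ starting at $0$. Take paths that run quickly to $t$, rest there for a time $s<1$, and then run quickly to $t'$. In the limit,
$$\mathcal L\Phi_0(t',e^{sR(t)}w)=0\qquad\text{for all }t,t'\in(\ell_-,\ell_+),\ 0\le s<1 .$$

By (2.4), $\dot\Phi_0/\Phi_0=\lambda(t')$ at all these points. Therefore $\ddot\Phi_0/\Phi_0$ is independent of $s$ there. Taking $t'=t$ in $\mathcal L\Phi_0=0$, we see that $\log\Phi_0(t,e^{sR(t)}w)$ is affine in $s$.

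Expand $w$ in eigenvectors of the symmetric matrix $R(t)$. Then $\Phi_0(t,e^{sR(t)}w)^2$ is a sum of exponentials in $s$, whose largest and smallest exponents have positive coefficients. These exponents must coincide. So $w$ is an eigenvector of $R(t)$ for every $t$.

The Jacobi equation therefore splits off the line $\mathbb Rw$, and $S^\pm w=\mu_\pm w$ with $\mu_+>\mu_-$. Now (2.4) gives $-\mathcal L\Phi_0/\Phi_0=(\mu_+-\mu_-)^2/4>0$, a contradiction. This proves the claim.

### Step 4: conclusion

The probability of staying in $SM$ until time $1$ is $O(d(z))$, so $Q_1|w|\le Cd|w|$. By (2.3), $Q_1\Phi_0\le\frac12\Phi_0$ where $d$ is small. The claim and upper semicontinuity then give $Q_1\Phi_0\le\theta\Phi_0$ everywhere, with $\theta<1$. Since also $Q_1|w|\le C\Phi_0$, we get $Q_{j+1}|w|\le C\theta^j|w|$.

Fix $T$ with $Q_T|w|<|w|$. By compactness, $Q_T^k|w|<|w|$ for some $k$. Put
$$\Phi=\int_0^TQ_s^k|w|\,ds .$$
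This function is positive and homogeneous. It is smooth, because each derivative of the integrand with respect to the initial point is bounded by the integrable variable $C\exp(C\max_{s\le T}|t_s|)$. By the Feynman–Kac formula, $(\mathcal L-k\chi)\Phi=Q_T^k|w|-|w|<0$. As $\chi=0$ on $M$, $\Phi$ is a weight. ∎

## 3. Reduction to compact support

**Lemma 5.** *Let $\Xi\in\mathbb C^n\setminus0$, with $\Xi$ real if $n=2$. If $h\in C^\infty(S^{n-1})$ and $(\Xi\cdot v)h$ has degree $\le m$, then $h$ has degree $\le m-1$.*

*Proof.* Treat even and odd parts separately and extend homogeneously. Then $(\Xi\cdot v)h=p$ on $\mathbb R^n\setminus0$, with $p$ a homogeneous polynomial of degree $\le m$. The form $\Xi\cdot v$ has a real zero $v_0\neq0$. Taylor expansion shows that it divides $p$ in $\mathbb C[[v-v_0]]$. Using $\Xi\cdot v$ as one of the complex affine coordinates centred at $v_0$, we see that it divides $p$ as a polynomial. ∎

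Let $u$ be as in Theorem 4. The operator $X+A$ raises degree by at most one. So we may subtract from $u$ its components of degree $<m$, and must then prove $u=0$.

Let $\rho$ be a boundary defining function, and suppose $u=\rho^jh$ with $j\ge1$ and $h$ smooth. Then $\rho^{1-j}(X+A)u=j(X\rho)h+O(\rho)$ has degree $\le m$. By Lemma 5, $h|_{\partial SM}$ has degree $\le m-1$, so it vanishes. By induction, $u$ vanishes to infinite order on $\partial SM$.

Extend $u$ by zero and $A$ smoothly. From now on, **$u\in C^\infty(S\hat M)$ is supported in $SM$ and has no components of degree $<m$, and $f=(X+A)u$ has degree $\le m$.**

## 4. Analyticity in the velocity

**Proposition 6.** *There is $c>0$ such that the spherical harmonic components of $u$ satisfy $\|u_k\|_{C^j}\le C_je^{-ck}$ for all $j,k$.*

The proof is a Carleman-type estimate whose large parameter is the number of velocity derivatives. Large powers of the vertical frequency were used in negative curvature in [PS].

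### Step 1: the equations

On $TM\oplus TM=\{(x,v,w)\}$, let $X$ and $H$ be the horizontal lifts of $v$ and $w$. Write $\partial^v_a=\langle a,\nabla_v\rangle$, $\partial^w_a=\langle a,\nabla_w\rangle$ and $V=\partial_w^v$. Then
$$[V,X]=H,\qquad[V,H]=0,\qquad[X,H]=\partial^v_{R(w,v)v}+\partial^w_{R(w,v)w}.$$

Let $\Sigma=\{x\in M,\ |v|=|w|=1\}$. Extend the weight to $\Sigma$ as $(\Phi(x,v,w^\perp)^2+\langle v,w\rangle^2)^{1/2}$, where $w^\perp=w-\langle v,w\rangle v$. This is $C^1$, and we make it smooth by a $C^1$-small change near $w=\pm v$. Extend it homogeneously, with degree $1$ in $w$ and degree $-1$ in $v$, and put $\phi=\log\Phi$. The function $\partial_v^w\phi$ vanishes only where $w\perp v$, and there $\mathcal L\Phi<0$. By compactness,
$$-\mathcal L\Phi/\Phi+C(\partial_v^w\phi)^2\ge c>0\quad\text{on }\Sigma. \tag{4.1}$$

Extend $u$ homogeneously with degree $0$ in $v$, and $A,f$ with degree $1$. Set
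$$U_N=\Phi^{-N}V^Nu,\qquad F_N=\Phi^{-N}V^N(f-Au).$$
Since $\nabla_wV^{N+1}u=(N+1)\nabla_vV^Nu$ and $V^{N+1}X=XV^{N+1}+(N+1)HV^N$, we have
$$\Phi U_{N+1}=(V+NV\phi)U_N, \tag{4.2}$$
$$\Phi\big(\nabla_w+(N+1)\nabla_w\phi\big)U_{N+1}=(N+1)(\nabla_v+N\nabla_v\phi)U_N, \tag{4.3}$$
$$\Phi\big(X+(N+1)X\phi\big)U_{N+1}=-(N+1)(H+NH\phi)U_N+\Phi F_{N+1}. \tag{4.4}$$

Each $U_N$ has degree zero in both $v$ and $w$. We can therefore read these as equations on $\Sigma$, replacing the vector fields acting on $U_N,U_{N+1}$ by their parts tangent to $\Sigma$. On $\Sigma$, the first commutator becomes $[V,X]=H-\langle v,w\rangle X$.

With norms in $L^2(\Sigma)$, put
$$\Lambda_N=\|XU_N\|+\|\nabla_wU_N\|+(N+1)\|U_N\|,\qquad E_N=\Lambda_N+\|HU_N\|+\|\nabla_vU_N\|.$$
All constants below are independent of $N$. Equations (4.2)–(4.4) give
$$\|U_N\|\le CE_{N-1},\qquad\Lambda_N\le C(NE_{N-1}+\|F_N\|). \tag{4.5}$$
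Write $U=U_N$, $E=E_N$ and $\varepsilon=\Lambda_N+N^{-1/2}E$.

### Step 2: a multiplier inequality

Let $Y,B$ be real vector fields on $\Sigma$ such that $Y,B,[V,Y],[V,B]$ are smooth combinations of $X$, $H$ and vertical fields. Suppose that
$$YVU+NBU+N^2bU=h,$$
where $b$ is real and $Y,B,b$ are independent of $N$. Then
$$N\|BU\|^2-\mathrm{Re}(VU,[Y,B]U)\le C\big(\|YU\|E+N^2\|U\|^2+N^{-1}(E^2+\|h\|^2)\big). \tag{4.6}$$

To prove this, pair the equation with $2BU$ and take real parts. The term $N^2\int bB|U|^2$ is $O(N^2\|U\|^2)$. For the second-order term, integrate the identity
$$Y(VU\cdot BU)+V(YU\cdot BU)-B(YU\cdot VU)=2YVU\cdot BU+[V,Y]U\cdot BU+VU\cdot[Y,B]U+YU\cdot[V,B]U,$$
where the dot is the real inner product. By Section 3 there are no boundary terms, so
$$2\mathrm{Re}(YVU,BU)=-\mathrm{Re}(VU,[Y,B]U)+O\big((\|YU\|+\|BU\|)E\big).$$
Young's inequality gives (4.6).

### Step 3: $\nabla_vU$ is almost parallel to $\nabla_w\phi$

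For a vector field $e$ on $M$, let $a=e-(\partial_e^w\phi)w$. Then $\partial_a^w\phi=0$ by homogeneity. Contract (4.3) with $a$ and substitute (4.2). This gives an equation as in Step 2 with
$$Y=\partial_a^w,\qquad B=(V\phi)Y-\partial_a^v,\qquad\|h\|\le CE .$$
All these fields are vertical, so (4.6) gives $N\|BU\|^2\le CE^2$. Hence $\|\partial_a^vU\|\le C\varepsilon$. Taking finitely many $e$ that span $TM$, we obtain
$$\|\nabla_vU-(VU)\nabla_w\phi\|\le C\varepsilon,\qquad\|(\partial_v^w\phi)VU\|\le C\varepsilon. \tag{4.7}$$
The second bound follows from the first because $\langle v,\nabla_vU\rangle=0$.

### Step 4: the main estimate

Substituting (4.2) into (4.4) gives an equation as in Step 2 with
$$Y=X,\qquad B=H+(X\phi)V+(V\phi)X,\qquad\|h\|\le C(E+\|F_{N+1}\|).$$
Modulo multiples of $X$, of $B$ and of $w$-derivatives,
$$[X,B]\equiv\partial^v_{Rw}+\big(X^2\phi+(X\phi)^2\big)V .$$
By (4.7), $[X,B]U$ thus differs from $(\mathcal L\Phi/\Phi)VU$ by a term of norm $O(\varepsilon+\|BU\|)$. Combining (4.6), (4.1) and (4.7), and absorbing $\|BU\|E$ by Young's inequality, we get
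$$N\|BU\|^2+\|VU\|^2\le C\big(\varepsilon E+N^{-1}\|F_{N+1}\|^2\big).$$
Also $E\le C(\|BU\|+\|VU\|+\varepsilon)$, by (4.7) and the definition of $B$. For large $N$ the term $N^{-1/2}E^2$ can be absorbed, and (4.5) gives
$$E_N\le C\big(NE_{N-1}+\|F_N\|+N^{-1/2}\|F_{N+1}\|\big). \tag{4.8}$$

### Step 5: induction

Let $e_N=E_N/(N+1)!$. As $f$ and $A$ have finite degree, $|V^jf|+|V^jA|\le C^{j+1}j!$ on $\Sigma$. Leibniz's rule and (4.5) give
$$\|F_N\|/N!\le C^{N+1}+\sum_{j=1}^NC^je_{N-j}.$$
Insert this into (4.8). The term $e_N$ on the right has coefficient $O(N^{-1/2})$ and can be absorbed. So for large $N$, with a new $C$,
$$e_N\le C^{N+1}+\sum_{j=1}^NC^je_{N-j}.$$
By induction $e_N$ grows at most geometrically. Therefore $\|V^Nu\|\le C^{N+1}N!$.

The average of $V^{2N}u$ over unit $w$ is $c_N\Delta_v^Nu$, where $\Delta_v$ is the Euclidean Laplacian on $T_xM$ and $c_N\ge C^{-N}$. On $|v|=1$, the operator $\Delta_v^N$ multiplies $u_k$ by
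$$\prod_{j<N}\big(2j(2j+2-n)-k(k+n-2)\big),$$
which has modulus at least $(k^2/2)^N$ when $k\ge4N$. So $\|u_k\|\le C(CN/k)^{2N}$ for $k\ge4N$. Taking $N$ to be a small multiple of $k$ gives exponential decay in $L^2$. The $u_k$ are bounded in every Sobolev space, so interpolation proves Proposition 6. ∎

## 5. Proof of Theorem 4 for $n\ge3$

We prove unique continuation from $\hat M\setminus M$. The use of analyticity in only some of the variables is in the spirit of Tataru [T].

Write $\zeta=v+iw\in T_xM\otimes\mathbb C$, and let $\Omega_\delta$ be the $\delta$-neighbourhood of the real unit sphere. On great circles, $u_k$ is a trigonometric polynomial of degree $k$. Hence $|u_k(v\cosh t+iw\sinh t)|\le e^{k|t|}\sup|u_k|$ for orthonormal $v,w$. The same holds for its $x$-derivatives in an orthonormal frame. By Proposition 6, for some $\delta>0$ the homogeneous function $u$ extends to $\zeta\in\Omega_{4\delta}$, smoothly in $(x,\zeta)$ and holomorphically in $\zeta$. There
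$$(Z+A)u=f,\qquad Z=X+iH=\zeta\cdot\nabla,$$
where $\nabla$ is the horizontal gradient and the dot is complex bilinear.

Suppose $u\ne0$, and let $\mathcal C\subsetneq\hat M$ be the projection of its support. Take $y\notin\mathcal C$ close to $\mathcal C$, and a nearest point $x_0\in\mathcal C$. The function
$$\psi=\mathrm{dist}(y,x_0)-\mathrm{dist}(y,\cdot)-\mathrm{dist}(x_0,\cdot)^2$$
is smooth near $x_0$. It satisfies $\psi(x_0)=0$, $d\psi(x_0)\ne0$, and $\psi<0$ on $\mathcal C\setminus\{x_0\}$.

Let $\chi$ be a cutoff equal to $1$ near $x_0$ and supported in a ball of small radius $\varrho$ about $x_0$. Put
$$\tilde u=e^{\tau\psi}\chi u,\qquad\tilde f=e^{\tau\psi}\chi f,\qquad P=Z-\tau Z\psi .$$
Then $(P+A)\tilde u=\tilde f+O(e^{-c\tau})$. Moreover, $\tilde u$ and its first derivatives are $O(\tau)$.

Fix a smooth $O(n)$-invariant function $\beta(\zeta)\in[0,1]$, equal to $0$ on $\Omega_\delta$ and to $1$ outside $\Omega_{2\delta}$. For $0<\epsilon<1$ define
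$$\|h\|^2=\int_{\hat M}\int_{\Omega_{3\delta}}|h|^2e^{-2\epsilon\tau\beta},\qquad\|h\|_0^2=\int_{\hat M}\int_{\Omega_{\delta/2}}|h|^2,\qquad\mathcal N=\|\nabla\tilde u\|_0+\tau\|\tilde u\|_0 .$$
Below, $\tau$ is large and $C$ is independent of $\tau,\epsilon,\chi$. The terms $O(e^{-c\tau})$ may depend on $\epsilon$ and $\chi$. The region $\beta=1$ contributes only such terms.

### Step 1: a Carleman estimate

Parallel transport preserves $\beta$, the fibre domains and the fibre measure. So we may integrate by parts horizontally. The vector $T=(\nabla+\tau\nabla\psi)\tilde u$ is holomorphic in $\zeta$, and $P^*\tilde u=-\bar\zeta\cdot T$. Expanding the square gives, in either norm,
$$\|\nabla\tilde u\|^2+\tau^2\|\tilde u\|^2\le C\|T\|^2. \tag{5.1}$$

The commutator $[P^*,P]=-2i[X,H]+\tau(Z\bar Z\psi+\bar ZZ\psi)$ is a vertical field plus a function of size $O(\tau)$. Cauchy estimates on balls of radius $1/\tau$ give $\|\partial_\zeta\tilde u\|\le C\tau\|\tilde u\|+O(e^{-c\tau})$. Therefore
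$$\|\bar\zeta\cdot T\|^2\le\|P\tilde u\|^2+C\tau\|\tilde u\|^2+O(e^{-c\tau}). \tag{5.2}$$

For any holomorphic $T$, the function $q=\bar\zeta\cdot T$ is biharmonic in $\zeta$, and $T_j=\partial q/\partial\bar\zeta_j$. Interior estimates for biharmonic functions give
$$|T(\zeta_0)|^2\le Cs^{-2-2n}\int_{B(\zeta_0,s)}|\bar\zeta\cdot T|^2 .$$
We use this first with $s=\delta/2$. We then use it with $s=(\epsilon\tau)^{-1/2}$. On a ball of that radius, Taylor's formula shows that $e^{-\epsilon\tau\beta}$ is uniformly comparable to $|e^l|$ for a complex affine function $l$, and we apply the inequality to $e^lT$. Integrating in $\zeta_0$ and $x$ gives
$$\|T\|_0^2\le C\|\bar\zeta\cdot T\|^2,\qquad\|T\|^2\le C\epsilon\tau\|\bar\zeta\cdot T\|^2+O(e^{-c\tau}). \tag{5.3}$$

By (5.1) and (5.3), $\tau\|\tilde u\|^2\le C\epsilon\|\bar\zeta\cdot T\|^2+O(e^{-c\tau})$. Fix $\epsilon$ small enough to absorb this term in (5.2). Then
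$$\tau^{1/2}\|\tilde u\|+\mathcal N\le C\|P\tilde u\|+O(e^{-c\tau}).$$
The first term absorbs $A\tilde u$. All norms on functions of degree $\le m$ are equivalent, so
$$\mathcal N\le C\|\tilde f\|_{L^2(S\hat M)}+O(e^{-c\tau}). \tag{5.4}$$

### Step 2: eliminating the source

Let $\mathcal H$ be the space of holomorphic $L^2$ functions on $\Omega_{\delta/4}$ whose restrictions to $S^{n-1}$ have no components of degree $<m$. Let $\Pi$ be the projection onto degrees $>m$. For every $\eta>0$ there is $C_\eta$ such that, for all $\Xi\in\mathbb C^n$ and $h\in\mathcal H$,
$$\|(\Xi\cdot v)h\|_{L^2(S^{n-1})}\le\eta|\Xi|\|h\|_{\mathcal H}+C_\eta\|\Pi((\Xi\cdot v)h)\|_{L^2(S^{n-1})}. \tag{5.5}$$
Otherwise there are unit vectors $\Xi_j$ and functions with $\|h_j\|_{\mathcal H}\le1/\eta$ for which the left side equals $1$ and $\Pi((\Xi_j\cdot v)h_j)\to0$. By Montel's theorem, a subsequence converges uniformly on the sphere. The limit contradicts Lemma 5. This is where $n\ge3$ is used.

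Use normal coordinates at $x_0$, and an orthonormal frame agreeing with the coordinate frame at $x_0$. Let $P_0=v\cdot(\partial_x-\tau\,d\psi(x_0))$. Cauchy estimates bound vertical derivatives of $\tilde u$, on $\Omega_{\delta/4}$ and on the sphere, by $C\|\tilde u\|_0$. So on the real sphere bundle,
$$\tilde f=P_0\tilde u+\mathcal R,\qquad\|\mathcal R\|_{L^2}\le C(\varrho+\tau^{-1})\mathcal N+O(e^{-c\tau}).$$
Take the Fourier transform in $x$ and apply (5.5) with $\Xi=i\xi-\tau\,d\psi(x_0)$. Since $\Pi\tilde f=0$, this gives
$$\|P_0\tilde u\|_{L^2}\le C\eta\mathcal N+CC_\eta\|\mathcal R\|_{L^2}.$$
By (5.4),
$$\mathcal N\le C\big(\eta+(1+C_\eta)(\varrho+\tau^{-1})\big)\mathcal N+O(e^{-c\tau}).$$
Choose $\eta$ small, then $\varrho$ small, and let $\tau\to\infty$. We obtain $\|e^{\tau\psi}\chi u\|_0=O(e^{-c\tau})$. Hence $\chi u=0$ where $\psi>-c$. This contradicts $x_0\in\mathcal C$. ∎

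## 6. Proof of Theorem 4 for $n=2$

We follow the method of holomorphic integrating factors of [PSU12, PSU13]. Here the logarithm of the integrating factor is only a distribution on $SM$, so it cannot be exponentiated there. Proposition 6 lets us work instead on a circle inside the fibrewise unit disc, as in the twistor viewpoint of [BP].

Passing to a double cover, assume $M$ is oriented. In this section $V$ generates rotation of the fibres, $H=[V,X]$, and $K$ is the Gauss curvature. Thus $[V,H]=-X$ and $[X,H]=KV$. Subscripts now denote Fourier modes: $Vq_k=ikq_k$ for $k\in\mathbb Z$. The operators $\eta_\pm=\frac12(X\mp iH)$ shift modes by $\pm1$.

### Step 1: the Pestov inequality

The function $y=\Phi(x,v,v^\perp)>0$ satisfies $X^2y+Ky<0$. So, after extending $y$, we have $X^2y+\beta Ky\le0$ on a slightly larger compact surface $M_1$, for some constant $\beta>1$.

Let $\mathbb X=X+A$ with $A$ any skew-Hermitian attenuation, and let $q\in C_c^\infty(SM_1^\circ)$. Expanding $\|(\mathbb X-Xy/y)q\|^2\ge0$ gives $(Kq,q)\le\beta^{-1}\|\mathbb Xq\|^2$. The commutator relations give
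$$[\mathbb XV,V\mathbb X]=\mathbb X(A_0-\mathbb X)+(KV+F_A)V,\qquad F_A=X(VA)-HA+[A,VA].$$
Pairing with $q$, we obtain, with $c=1-\beta^{-1}$,
$$\|V\mathbb Xq\|^2-\|\mathbb Xq\|^2\ge c\|\mathbb XVq\|^2-\mathrm{Re}(F_Aq,Vq)-\mathrm{Re}(A_0q,\mathbb Xq). \tag{6.1}$$

### Step 2: an integrating factor

Choose a real $\vartheta\in C^\infty(M_1)$ with $\Delta\vartheta=(X^2+H^2)\vartheta=1$. For $A=0$, (6.1) gives $\|Xq\|\le\|VXq\|$. As in [PSU15], the Hahn–Banach theorem then gives $h\in L^2$ with $(VXq,h)=(Xq,\vartheta)$ for all $q$. The distribution $W=\vartheta+Vh$ satisfies $XW=0$, $W_0=\vartheta$ and $\|W_k\|=O(|k|)$. Hence
$$\omega=W_0+2\sum_{k\ge1}W_{2k}\qquad\text{satisfies}\qquad X\omega=(\eta_--\eta_+)\vartheta=iH\vartheta .$$

For $0<\rho<1$, write $q^\rho=\sum\rho^kq_k$ and $X^\rho=\rho\eta_++\rho^{-1}\eta_-$, so that $(Xq)^\rho=X^\rho q^\rho$. On $SM_1^\circ\times(0,1)$ we have
$$(\rho\partial_\rho+iV)\omega^\rho=0,\qquad X^\rho\omega^\rho=i(H\vartheta)^\rho .$$
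The real and imaginary parts of these two vector fields span the tangent space. The system is therefore elliptic, and $\omega^\rho$ is smooth.

### Step 3: conclusion

Let $\theta$ be the angle between $v$ and a nowhere vanishing vector field on $M_1$. Put
$$u'=e^{i(m-1)\theta}u,\qquad f'=e^{i(m-1)\theta}f,\qquad A'=A-i(m-1)X\theta .$$
Then $A'$ is a skew-Hermitian attenuation, $(X+A')u'=f'$, and $f'$ has only modes $\ge-1$.

By Proposition 6, we can fix $\rho<1$ such that $(u')^\rho$ converges in $C^\infty$. For $s>0$, set
$$A_s=A'-isH\vartheta,\qquad q=e^{s\omega^\rho}(u')^\rho .$$
The function $q$ is smooth and supported in $SM$. Also $(X^\rho+A_s^\rho)q=e^{s\omega^\rho}(f')^\rho$ has only modes $\ge-1$. Therefore the smooth function $p=\sum_{k\le-1}\rho^{|k|}q_k$ satisfies
$$\mathbb Xp=b_{-1}+b_0,\qquad\mathbb X=X+A_s,$$
for some modes $b_{-1},b_0$.

Apply (6.1) to $p$. The left side equals $-\|b_0\|^2\le0$. On the right, $F_{A_s}=F_{A'}+is$, and $F_{A'}$ has finite degree. So
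$$-\mathrm{Re}(F_{A_s}p,Vp)\ge(s-C)\sum|k|\|p_k\|^2 .$$
The zeroth mode of $A_s$ is $A_0$, and $(\mathbb XVp)_{-1}=-2ib_{-1}+iA_0p_{-1}$. Hence
$$|(A_0p,\mathbb Xp)|\le C\|p\|\|b_{-1}\|\le c\|\mathbb XVp\|^2+C\|p\|^2 .$$
The constants are independent of $s$, so $p=0$ for large $s$.

Thus $q$ has only nonnegative modes, and so does $(u')^\rho=e^{-s\omega^\rho}q$. This means $u_k=0$ for $k\le-m$. Applying the same argument to the complex conjugate equation gives $u_k=0$ for $k\ge m$. By the normalization in Section 3, $u=0$. ∎
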